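\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremnn}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\thanks{2020 \emph{Mathematics Subject Classification.} Primary 20F69; Secondary 20J05, 43A07, 51F30}

\title{A homological obstruction to finite decomposition complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that uniformly finite homology in high degrees obstructs finite decomposition complexity. We use this to produce a finitely presented exact group, and a graph of subexponential growth, which do not have finite decomposition complexity, so that this property is strictly stronger than Yu's property A. We also show that Thompson's groups $F$, $T$ and $V$ do not have finite decomposition complexity.
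\end{abstract}

\maketitle

A countable group is exact precisely when it acts amenably on some compact space, or equivalently when it has Yu's property A \cite{Yu,HR,Ozawa}. Exactness is often proved by cutting the group repeatedly into simpler pieces, and Guentner, Tessera and Yu \cite{GTY1,GTY2} made this procedure into a coarse invariant, \emph{finite decomposition complexity} (FDC). It holds for groups of finite asymptotic dimension, for countable linear groups and for elementary amenable groups. It is preserved by extensions, amalgams and direct unions, and it implies the stable Borel conjecture for closed aspherical manifolds. Dranishnikov and Zarichnyi \cite{DZ} introduced a weakening, \emph{straight} finite decomposition complexity (sFDC), which also follows from asymptotic property C. For spaces of bounded geometry we have
\[
\text{finite asymptotic dimension}\implies\text{FDC}\implies\text{sFDC}\implies\text{property A}.
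\]
To our knowledge it has remained open since \cite{GTY1,GTY2,DZ} whether every amenability phenomenon of this kind comes from a decomposition: no group, and no space of bounded geometry, was known to have property A without having FDC.

Brodzki, Niblo, Nowak and Wright \cite{BNNW}, extending a theorem of Block and Weinberger \cite{BW}, showed that exactness is detected by uniformly finite homology in degree zero. In this paper we show that decomposition complexity is constrained by uniformly finite homology in \emph{high} degrees (Theorem \ref{vanishing}). This allows us to separate the two properties. Theorems \ref{graph} and \ref{group} give the following.

\begin{theoremnn}
There is a finitely presented exact group which does not have straight finite decomposition complexity. There is also a connected graph of bounded degree and subexponential growth which does not have straight finite decomposition complexity. Both have property A, and neither has FDC or asymptotic property C.
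\end{theoremnn}

The obstruction takes its simplest form for groups of type $FP_\infty$ (Theorem \ref{fp} and Corollary \ref{thompson}).

\begin{theoremnn}
Let $G$ be a group of type $FP_\infty$ with straight finite decomposition complexity. Then there is an integer $d$ such that $H_n^{uf}(\Lambda)=0$ for every subgroup $\Lambda\le G$ and every $n>d$. In particular Thompson's groups $F$, $T$ and $V$ do not have FDC.
\end{theoremnn}

The closest earlier result on $F$ that we know is due to Wu and Chen \cite{WC}. They showed that FDC fails for the word metric of the standard \emph{infinite} generating set, which is not a proper metric. Recently $F$ has been shown to be non-amenable \cite{OpenAI} and not weakly amenable \cite{Fujiwara}. We use neither fact.

The second theorem is a coarse analogue of Kropholler's theorem \cite{Kropholler} that hierarchically decomposable groups of type $FP_\infty$ have finite rational cohomological dimension. That theorem was our model, although we use no complete cohomology. In Section \ref{killing} we kill homology using diagonal maps and the K\"unneth formula, a device which goes back to Baumslag, Dyer and Heller \cite{BDH}. Leary's embedding theorem for groups of type $FP_2$ \cite{Leary} is a related result. We also recall commuting copies of a group being used in a similar way in a recent announcement on embeddings into groups of type $F_\infty$, which we have not been able to consult, and we claim no priority for that idea. The existence argument in Section \ref{exact} follows the pattern by which Wesolek and Williams \cite{WW} obtained amenable groups that are not elementary amenable. It does not exhibit a presentation of the group. The graph, on the other hand, is constructed directly.

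\section{Controlled complexes}

All coefficients are real. Every chain complex is concentrated in non-negative degrees and carries an augmentation $\varepsilon$ with $\varepsilon\partial=0$, and every chain map is required to preserve the augmentation. We write $Q_{\le n}$ for the part of a complex $Q$ in degrees at most $n$. When a basis is specified, $\norm{\cdot}$ is the corresponding $\ell^1$-norm.

For a set $Y$ let $C(Y)$ be the standard complex, in which $C_n(Y)$ has as a basis the \emph{simplices} $(y_0,\dots,y_n)\in Y^{n+1}$. A metric space $Y$ has \emph{bounded geometry} if, for each radius, the balls of that radius have uniformly bounded cardinality. The \emph{uniformly finite homology} $H_*^{uf}(Y)$ of such a space \cite{BW} is the homology of the complex of possibly infinite sums of simplices in which the coefficients, and the diameters of the simplices that occur, are bounded.

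Countable groups are always given proper left invariant metrics. Then $H_n^{uf}(G)\cong H_n(G,\ell^\infty(G))$, see \cite{BNW}. By Poincar\'e duality
\begin{equation}\label{torus}
H_n^{uf}(\Z^n)\cong H^0(\Z^n,\ell^\infty(\Z^n))=\R.
\end{equation}

\begin{definition}
A \emph{controlled complex} over a metric space $X$ is a chain complex $Q$ with a basis in each degree, together with a \emph{position} $|b|\in X$ for each basis element $b$, for which there are constants $a_0,a_1,\dots\geq0$ with the following properties. If $b$ has degree $0$ then $|\varepsilon(b)|\le a_0$. If $b$ has degree $n\ge1$ then $\norm{\partial b}\le a_n$, and every basis element occurring in $\partial b$ has its position within distance $a_n$ of $|b|$.
\end{definition}

The constants $a_n$ may grow arbitrarily fast, and $Q$ need not be acyclic.

\begin{definition}\label{dominate}
Let $Q$ be a controlled complex over $X$. A space $Y$ of bounded geometry is \emph{$n$-dominated} by $Q$ if there are a coarse embedding $i:Y\to X$ and a chain map $f:C_{\le n}(Y)\to Q_{\le n}$ with the following property. For every $t$ there is $t'$ such that, for each simplex $\sigma=(y_0,\dots,y_j)$ of diameter at most $t$, the chain $f(\sigma)$ has norm at most $t'$ and involves only basis elements positioned within distance $t'$ of $i(y_0)$.
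\end{definition}

We next recall the property that we wish to obstruct. A subset $V$ of a metric space is \emph{$r$-decomposable} over a family $\cV$ of subsets if $V=V^0\cup V^1$, where each $V^i$ is a union of members of $\cV$ lying at pairwise distance greater than $r$.

\begin{definition}[\cite{DZ}]
A metric space $X$ has \emph{straight finite decomposition complexity} if for every sequence $r_1<r_2<\cdots$ there are an integer $m$ and families $\cV_0=\{X\},\cV_1,\dots,\cV_m$ of subsets of $X$ such that every member of $\cV_{i-1}$ is $r_i$-decomposable over $\cV_i$, and the members of $\cV_m$ have uniformly bounded diameter.
\end{definition}

Finite decomposition complexity is the stronger condition that a bounded family can be reached even when each $r_i$ is announced only after $\cV_{i-1}$ has been chosen. We will use only the definition of sFDC.

\section{Vanishing in high degrees}

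Our aim in this section is the following theorem.

\begin{theorem}\label{vanishing}
Let $X$ be a metric space with sFDC and let $Q$ be a controlled complex over $X$. There is an integer $d$ such that, for every $n>d$, every space $Y$ which is $n$-dominated by $Q$ satisfies $H_n^{uf}(Y)=0$.
\end{theorem}

Fix $Q$ and its constants $a_n$. For a partition $\cP$ of $X$ into non-empty pieces, let $A(\cP)$ be the oriented chain complex of the simplicial complex whose simplices are all the non-empty finite subsets of $\cP$. Thus a tuple of pieces with a repeated entry represents zero. A \emph{$(d,c)$-map} for $\cP$ is a chain map $\phi:Q\to A(\cP)$ such that
\begin{enumerate}
\item $\phi$ vanishes in all degrees greater than $d$,
\item for each basis element $b$ we have $\norm{\phi(b)}\le c$, and every piece occurring in $\phi(b)$ meets the closed ball $B(|b|,c)$.
\end{enumerate}
We say that $\cP'$ is an \emph{$r$-refinement} of $\cP$ if each piece of $\cP$ is a union of pieces of $\cP'$, its \emph{children}, and these children can be divided into two classes so that distinct children in the same class are at distance greater than $r$.

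\begin{lemma}\label{refine}
Given $d$ and $c$ there are numbers $r$ and $c'$, depending only on $d$, $c$ and the constants $a_n$, such that if $\cP$ has a $(d,c)$-map then every $r$-refinement of $\cP$ has a $(2d+1,c')$-map.
\end{lemma}

\begin{proof}
Put $e_n=c+a_1+\dots+a_n$ and $r=2e_{2d+2}$. Let $\phi$ be a $(d,c)$-map for $\cP$, let $\cP'$ be an $r$-refinement, and let $\pi:\cP'\to\cP$ send each piece to the piece containing it.

For a basis element $b$ of degree $n$ set $B_b=B(|b|,e_n)$. Let $K_b$ be the simplicial complex whose simplices are the sets of at most $d+1$ pieces of $\cP$, all meeting $B_b$. Let $L_b$ be the complex whose simplices are the finite sets of pieces of $\cP'$, all meeting $B_b$, whose image under $\pi$ has at most $d+1$ elements. Then $\phi(b)$ is a chain in $K_b$. If $b'$ occurs in $\partial b$ then $B_{b'}\subseteq B_b$, and so $L_{b'}\subseteq L_b$.

For each piece of $\cP$ meeting $B_b$ choose a child meeting $B_b$. This defines a simplicial section $\iota:K_b\to L_b$ of $\pi$. Order the vertices of $L_b$, and for a simplex with vertices $v_0<\dots<v_j$ put
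\[
D[v_0,\dots,v_j]=\sum_{i=0}^j(-1)^i[\iota\pi v_0,\dots,\iota\pi v_i,v_i,\dots,v_j].
\]
Each term has the same image in $\cP$ as the original simplex, so it lies in $L_b$. The operator $D$ is the usual prism operator, and
\[
\partial D+D\partial=1-\iota_*\pi_*,\qquad \pi_*D=0.
\]
The second identity holds because $\iota\pi v_i$ and $v_i$ have the same image under $\pi$. In degree $j$ the norm of $D$ is at most $j+1$.

Using the maps $\iota$ and $D$ attached to $b$, we define $\phi'$ by induction on the degree:
\begin{equation}\label{lift}
\phi'(b)=\iota_*\phi(b)+D\phi'(\partial b),
\end{equation}
where the second term is omitted in degree $0$. We claim that $\phi'(b)$ is a chain in $L_b$, that $\pi_*\phi'(b)=\phi(b)$, and that $\partial\phi'(b)=\phi'(\partial b)$. In degree $0$ this is clear, and the augmentation is preserved. In positive degree, the inductive hypothesis shows that $z=\phi'(\partial b)$ is a chain in $L_b$ with $\partial z=0$ and $\pi_*z=\phi(\partial b)$. Hence \eqref{lift} defines a chain in $L_b$ with $\pi_*\phi'(b)=\phi(b)$, and
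\[
\partial\phi'(b)=\iota_*\phi(\partial b)+z-\iota_*\pi_*z=z.
\]

Now let $b$ have degree $2d+2$. The ball $B_b$ has diameter at most $r$, so it meets at most two children of any piece of $\cP$. A simplex of $L_b$ therefore has at most $2(d+1)$ vertices, which forces $\phi'(b)=0$. Since $\phi$ vanishes above degree $d$, formula \eqref{lift} then shows that $\phi'$ vanishes in all higher degrees as well.

Finally $\norm{\phi'(b)}\le m_n$ in degree $n$, where $m_0=c$ and $m_n=c+na_nm_{n-1}$. We may take $c'=\max\{e_{2d+1},m_0,\dots,m_{2d+1}\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
The partition $\cP_0=\{X\}$ has a $(0,a_0)$-map, given in degree $0$ by $b\mapsto\varepsilon(b)[X]$. Starting from $(d_0,c_0)=(0,a_0)$, apply Lemma \ref{refine} repeatedly to obtain numbers $r_i,d_i,c_i$ such that any $r_i$-refinement of a partition with a $(d_{i-1},c_{i-1})$-map has a $(d_i,c_i)$-map. These numbers do not depend on any partition, and after enlarging the $r_i$ we may assume that they increase.

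Let $\cV_0,\dots,\cV_m$ be the families provided by sFDC for this sequence. We construct partitions $\cP_i$, each piece of $\cP_i$ lying in a member of $\cV_i$. If $P\in\cP_{i-1}$ lies in $V=V^0\cup V^1\in\cV_{i-1}$, take as its children the non-empty intersections of $P$ with the members of $\cV_i$ making up $V^0$, and of $P\setminus V^0$ with those making up $V^1$. Then $\cP_i$ is an $r_i$-refinement of $\cP_{i-1}$. So $\cP_m$ has a $(d_m,c_m)$-map, and its pieces are uniformly bounded. Put $d=d_m$.

Order $\cP_m$ and choose a point in each piece. Sending an increasing tuple of pieces to the tuple of chosen points is a chain map $A(\cP_m)\to C(X)$. By composition we obtain a chain map $\psi:Q\to C(X)$ which vanishes above degree $d$, and for which $\psi(b)$ has uniformly bounded norm and is supported within a uniformly bounded distance of $|b|$.

Suppose that $n>d$ and that $Y$ is $n$-dominated by $Q$, by means of $i$ and $f$. Choose $\rho:X\to Y$ so that the distance from $x$ to $i\rho(x)$ exceeds the distance from $x$ to $i(Y)$ by at most $1$. If $x$ is within distance $t$ of $i(y)$ then $i\rho(x)$ is within distance $2t+1$ of $i(y)$, so the distance from $\rho(x)$ to $y$ is bounded in terms of $t$. The chain map
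\[
g=\rho_*\psi f:C_{\le n}(Y)\to C_{\le n}(Y)
\]
is therefore \emph{local}: for each $t$, it takes simplices of diameter at most $t$ to chains of uniformly bounded norm supported within a uniformly bounded distance. It vanishes in degree $n$.

Let $\kappa_y$ be the cone operator $(y_0,\dots,y_j)\mapsto(y,y_0,\dots,y_j)$. For $\sigma=(y_0,\dots,y_j)$ with $j\le n$ define inductively
\[
h(\sigma)=\kappa_{y_0}\bigl(\sigma-g\sigma-h\partial\sigma\bigr).
\]
The chain in brackets is a cycle, with augmentation zero when $j=0$, so $\partial h+h\partial=1-g$. By induction $h$ is local. Since $Y$ has bounded geometry, local maps extend to uniformly finite chains. Every uniformly finite $n$-cycle $z$ thus satisfies $z=\partial hz$.
\end{proof}

\section{Groups of type $FP_\infty$}

\begin{theorem}\label{fp}
Let $G$ be a group of type $FP_\infty$ over $\R$ which has sFDC. There is an integer $d$ such that $H_n^{uf}(\Lambda)=0$ for all subgroups $\Lambda\le G$ and all $n>d$. In particular the ranks of the free abelian subgroups of $G$ are bounded.
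\end{theorem}

\begin{proof}
Let $Q$ be a resolution of $\R$ by finitely generated free $\R G$-modules. The translates $ge$ of the free generators form a basis over $\R$, and we put $|ge|=g$. There are finitely many orbits of basis elements in each degree, so $Q$ is a controlled complex over $G$.

For a subgroup $\Lambda$, the complex $C(\Lambda)$ is free over $\R\Lambda$, so there is a $\Lambda$-equivariant chain map $C(\Lambda)\to Q$. In each degree there are finitely many $\Lambda$-orbits of simplices of diameter at most $t$, so this map satisfies the condition of Definition \ref{dominate}. Thus $\Lambda$ is $n$-dominated by $Q$ for every $n$, and Theorem \ref{vanishing} applies. The last statement follows from \eqref{torus}.
\end{proof}

\begin{corollary}\label{thompson}
No countable group containing Thompson's group $F$ has sFDC. In particular $F$, $T$ and $V$ have neither FDC nor asymptotic property C.
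\end{corollary}

\begin{proof}
Brown and Geoghegan \cite{BG} proved that $F$ is of type $FP_\infty$, and $F$ contains $\Z^n$ for every $n$. So $F$ does not have sFDC. This property passes to subspaces, and the restriction to $F$ of a proper left invariant metric on a larger group is again such a metric.
\end{proof}

\section{A graph of subexponential growth}

To go further we need controlled complexes which dominate $\Z^n$ for every $n$, over spaces which are known to have property A. In both of our examples the complex is assembled from a sequence of complexes, one degree being taken from each.

\begin{lemma}\label{splice}
Let $E^1,E^2,\dots$ be a finite or infinite sequence of chain complexes, with chain maps $f^k:E^{k+1}_{\le k}\to E^k_{\le k}$. Put $Q_0=E^1_0$ and $Q_k=E^k_k$ for $k\ge1$, with $Q_k=0$ if the sequence has ended. Take the augmentation and the boundary $Q_1\to Q_0$ from $E^1$, and for $k\ge1$ define the boundary $Q_{k+1}\to Q_k$ to be $f^k\partial$. Then $Q$ is a chain complex. For each term $E^n$ there is a chain map $E^n_{\le n}\to Q_{\le n}$, given by $f^j\cdots f^{n-1}$ in degree $j\ge1$ and by $f^1\cdots f^{n-1}$ in degree $0$.
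\end{lemma}

\begin{proof}
We have $\partial f^1\partial=f^1\partial\partial=0$ and $f^{k-1}\partial f^k\partial=f^{k-1}f^k\partial\partial=0$, so $Q$ is a complex. The second assertion follows from $f^j\partial f^{j+1}\cdots f^{n-1}=f^j\cdots f^{n-1}\partial$ and the corresponding identity in degree $1$.
\end{proof}

We call $Q$ the \emph{splice} of the sequence.

Graphs are identified with their vertex sets and given the path metric. For a graph $Y$ let $E(Y)$ be the oriented chain complex of its clique complex. The next lemma replaces $Y$ by a quasi-isometric graph whose local geometry depends only on $k$, while retaining the chains of degree at most $k$.

\begin{lemma}\label{thin}
For all positive integers $k,\Delta,s$ there is a constant $L$ with the following property. For every connected graph $Y$ of degree at most $\Delta$ there are a connected graph $Y'$, an $L$-quasi-isometry $i:Y\to Y'$ and a chain map $f:E_{\le k}(Y)\to E_{\le k}(Y')$ such that
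\begin{enumerate}
\item for $t\le s$, each ball of radius $t$ in $Y'$ has at most $(2t+1)^{2k+1}$ vertices,
\item for each simplex $\sigma$, the chain $f(\sigma)$ has norm at most $L$ and is supported within distance $L$ of $i(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the $k$-skeleton of the clique complex of $Y$, and give $\R^{2k+1}$ the supremum norm. Colour the vertices of $Y$ with $N=(\Delta+1)^3$ colours so that distinct vertices at distance at most $3$ have different colours. Choose points $p_1,\dots,p_N\in\R^{2k+1}$ in general position. Disjoint sets of at most $k+1$ of these points have disjoint convex hulls, and after rescaling we may assume that any two such hulls are at distance at least $s+1$. Let $\theta:K\to\R^{2k+1}$ be affine on simplices and send each vertex of colour $j$ to $p_j$.

Let $K'$ be an iterated barycentric subdivision of $K$ in which every simplex has image of diameter at most $1$. The number of iterations can be chosen to depend only on $k,\Delta,s$. For a vertex $v$ of $K'$ let $\sigma_v$ be the smallest simplex of $K$ containing it, and let $z(v)\in\Z^{2k+1}$ be obtained by rounding down the coordinates of $\theta(v)$. Adjacent vertices $v,w$ of $K'$ satisfy $\norm{z(v)-z(w)}_\infty\le1$. Call $v$ and $w$ \emph{close} if $\sigma_v\cap\sigma_w\ne\emptyset$. We observe:
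\begin{itemize}
\item[$(*)$] if some simplex of $K$ meets both $\sigma_v$ and $\sigma_w$, and $\norm{z(v)-z(w)}_\infty\le s$, then $v$ and $w$ are close.
\end{itemize}
Indeed the vertices of $\sigma_v\cup\sigma_w$ are within distance $3$ of each other, so have different colours. If the two simplices were disjoint we would have $\norm{\theta(v)-\theta(w)}_\infty\ge s+1$, contrary to the bound on $z(v)-z(w)$.

Write $v\sim w$ if $v$ and $w$ are close and $z(v)=z(w)$. By $(*)$ this is an equivalence relation. The vertices of $Y'$ are the equivalence classes, and two distinct classes are adjacent if they contain vertices which are adjacent in $K'$. The map $z$ descends to a $1$-Lipschitz map on $Y'$.

We claim that if $[w]$ is at distance $t\le s$ from $[v]$ then $w$ is close to $v$. For $t=0$ this holds by definition. For $t>0$ choose adjacent vertices $u,w'$ of $K'$ with $w'\sim w$ and with $[u]$ at distance $t-1$ from $[v]$. The simplices $\sigma_u$ and $\sigma_{w'}$ are faces of a single simplex of $K$. This simplex meets $\sigma_w$, and by induction it meets $\sigma_v$, so the claim follows from $(*)$.

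If two classes $[w_1],[w_2]$ in the ball of radius $s$ about $[v]$ have the same image under $z$, then $\sigma_v$ meets both $\sigma_{w_1}$ and $\sigma_{w_2}$, and $(*)$ gives $w_1\sim w_2$. So $z$ is injective on this ball, which proves (1).

Put $i(y)=[y]$. For each class choose a representative $v$ and a vertex $p([v])$ of $\sigma_v$. The map $p:Y'\to Y$ is $3$-Lipschitz, and $pi$ is within distance $1$ of the identity. Each simplex of $K$ contains a number of simplices of $K'$ which is bounded in terms of $k,\Delta,s$. Hence $i$ is Lipschitz and $ip$ is at bounded distance from the identity, with constants depending only on $k,\Delta,s$. Finally, let $f$ be the subdivision chain map followed by the chain map induced by $v\mapsto[v]$. The same bound gives (2).
\end{proof}

\begin{theorem}\label{graph}
There is a connected graph $X$ of bounded degree with
\[
\lim_{t\to\infty}\frac1t\log\sup_{x\in X}|B(x,t)|=0
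\]
which does not have sFDC.
\end{theorem}

Such a graph has property A, by a theorem of Tu \cite{Tu}.

\begin{proof}
Let $s_1,s_2,\dots$ be positive integers, to be chosen below. For each $n\ge1$ let $Y^n_{n+1}$ be $\Z^n$, with points adjacent when they are at distance $1$ in the supremum norm. For $k=n,n-1,\dots,1$ in turn, let $Y^n_k$ be the graph obtained from $Y^n_{k+1}$ by Lemma \ref{thin}, with parameters $k$, $\Delta=3^{2k+3}$ and $s=s_k$. Part (1) of the lemma, with $t=1$, shows that the required degree bound holds at each step. For $k\le n$ the composite $Y^n_k\to Y^n_1$ is an $M_k$-quasi-isometry, where $M_k$ depends on $k$ and $s_1,\dots,s_{k-1}$ but not on $n$.

Choose the $s_k$ successively so that
\[
M_k(2k+1)\frac{\log(2s_k+1)}{s_k}\le\frac1k.
\]
A ball of radius $js_k$ in $Y^n_k$ has at most $(2s_k+1)^{(2k+1)j}$ vertices. The graphs $Y^n_1$ have degree less than $27$, so for $n\ge k$ a ball of radius $t$ in $Y_1^n$ has at most $C_ke^{t/k}$ vertices, with $C_k$ independent of $n$. The finitely many graphs $Y^n_1$ with $n<k$ are quasi-isometric to free abelian groups, so they satisfy a bound of the same form.

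Form $X$ by identifying one vertex of $Y^n_1$ with the $n$th vertex of a ray, for every $n$. A ball of radius $t$ in $X$ meets at most $2t+1$ of the graphs $Y^n_1$, so $X$ has subexponential growth.

Let $Q^n$ be the splice of $E(Y^n_1),\dots,E(Y^n_n)$ along the chain maps of Lemma \ref{thin}. A basis element of $Q^n$ is a simplex in some $Y^n_k$, and we position it at the image in $Y^n_1\subseteq X$ of one of its vertices. By part (2) of the lemma the control constants of $Q^n$ in degree $k$ are bounded independently of $n$. Hence $Q=\bigoplus_nQ^n$ is a controlled complex over $X$.

The standard triangulation of $\R^n$ is a contractible $\Z^n$-invariant subcomplex of the clique complex of $Y^n_{n+1}$. There is therefore an equivariant chain map $C(\Z^n)\to E(Y^n_{n+1})$. Compose it with the map $E_{\le n}(Y^n_{n+1})\to E_{\le n}(Y^n_n)$ and then with the map of Lemma \ref{splice}. This shows that $\Z^n$ is $n$-dominated by $Q$, the coarse embedding being the quasi-isometry $\Z^n\to Y^n_1$. As $n$ is arbitrary, \eqref{torus} and Theorem \ref{vanishing} show that $X$ does not have sFDC.
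\end{proof}

\section{Killing homology in an exact group}\label{killing}

We now look for a replacement for Lemma \ref{thin} in the category of groups. We will use the fact that the class of countable exact groups contains $\Z$ and is closed under subgroups, extensions and increasing unions \cite{KW}, and under amalgamated free products and HNN extensions \cite{Dykema,Guentner,Tu}.

Generating sets are taken to be finite and symmetric and to contain the identity. For a generating set $S$ of $G$ let $R(G,S)$ be the simplicial set whose $n$-simplices are the tuples $(g_0,\dots,g_n)$ with $g_i^{-1}g_j\in S$ for all $i,j$. It is connected. Its chain complex $C(G,S)$ is a $G$-invariant subcomplex of $C(G)$, with finitely many orbits of simplices in each degree.

Given a group $G$, let $M=G*G$ and let $x,y:G\to M$ be the inclusions of the two factors. Define endomorphisms $\sigma$ and $\tau$ of $M$ by
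\[
\sigma x=y,\quad \sigma y=x,\qquad \tau x=y,\quad \tau y=1,
\]
where $1$ is the trivial homomorphism. Neither fixes a non-trivial element: $\sigma$ changes the factor containing the first letter of a reduced word, and $\tau^2$ is trivial. Put $\theta_1=\theta_2=\theta_3=\sigma$ and $\theta_4=\tau$. Take four copies $K_1,\dots,K_4$ of $M\times M$, and define embeddings $\alpha_i,\beta_i:M\to K_i$ by
\[
\alpha_i(m)=(m,m),\qquad\beta_i(m)=(m,\theta_i(m)).
\]

\begin{definition}
The group $\Phi(G)$ is the quotient of $K_1*K_2*K_3*K_4$ by the relations $\beta_i(m)=\alpha_{i+1}(m)$, for $m\in M$ and with $i$ taken modulo $4$.
\end{definition}

\begin{lemma}\label{amalgam}
Each $K_i$ embeds in $\Phi(G)$. If $G$ is finitely generated, or countable and exact, then so is $\Phi(G)$.
\end{lemma}

\begin{proof}
Since $\theta_i$ has no non-trivial fixed point, $\alpha_i(M)\cap\beta_i(M)$ is trivial. Let $A=K_1*_MK_2$, amalgamated along $\beta_1=\alpha_2$. The subgroups $\alpha_1(M)\le K_1$ and $\beta_2(M)\le K_2$ both meet the amalgamated subgroup trivially, so by the normal form theorem they generate a copy of $M*M$ in $A$. In the same way $\beta_4(M)$ and $\alpha_3(M)$ generate a copy of $M*M$ in $B=K_3*_MK_4$. Thus $\Phi(G)=A*_{M*M}B$, and the assertions follow.
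\end{proof}

Let $p_i,q_i:M\to\Phi(G)$ be the inclusions of the first and second factors of $K_i$. We regard $G$ as a subgroup of $\Phi(G)$ by means of $q_4x$, so that the iterates of $\Phi$ form an increasing sequence $G=\Phi^0(G)\le\Phi(G)\le\Phi^2(G)\le\cdots$.

\begin{lemma}\label{kill}
Let $S$ be a generating set of $G$ and let $n\ge0$. There is a generating set $T\supseteq S$ of $\Phi^n(G)$ such that the inclusion $R(G,S)\to R(\Phi^n(G),T)$ induces zero on $H_j$ for $1\le j\le n$.
\end{lemma}

\begin{proof}
There is nothing to prove for $n=0$. Let $n\ge1$, put $H=\Phi^{n-1}(G)$, and suppose that the inclusion of $R(G,S)$ in $R=R(H,S')$ induces zero on $H_j$ for $1\le j<n$. We must kill, in $\Phi(H)$, the image $w\in H_n(R)$ of an arbitrary class in $H_n(R(G,S))$.

Apply the K\"unneth formula to the diagonal map of the connected simplicial set $R(G,S)$. The terms of bidegree $(j,n-j)$ with $0<j<n$ vanish in $R\times R$. By naturality, the diagonal map of $R$ therefore sends $w$ to
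\[
w\times[\mathrm{pt}]+[\mathrm{pt}]\times w\in H_n(R\times R).
\]
Let $u,v:H\to\Phi(H)$ be homomorphisms with commuting images, and let $u\cdot v$ be their pointwise product. If $T$ is a generating set of $\Phi(H)$ containing $u(S')v(S')$, then $(h,h')\mapsto u(h)v(h')$ defines a simplicial map $R\times R\to R(\Phi(H),T)$. Consequently
\begin{equation}\label{additive}
(u\cdot v)_*w=u_*w+v_*w\quad\text{in }H_n(R(\Phi(H),T)).
\end{equation}
We use this for finitely many pairs $u,v$ which do not depend on $w$, and we fix $T$ large enough for all of them.

Now take $M=H*H$, with the notation used in the definition of $\Phi(H)$. For each homomorphism $u:M\to\Phi(H)$ occurring below write $[u]=(ux)_*w+(uy)_*w$. Since $\alpha_i=p_i\cdot q_i$ and $\beta_i=p_i\cdot(q_i\theta_i)$, equation \eqref{additive} gives
\[
[\alpha_i]=[p_i]+[q_i],\qquad[\beta_i]=[p_i]+[q_i\theta_i].
\]
For $i=1,2,3$ we have $[q_i\sigma]=[q_i]$, and so $[\beta_i]=[\alpha_i]$. For $i=4$ we have $[q_4\tau]=(q_4y)_*w$, and so
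\[
[\beta_4]=[\alpha_4]-(q_4x)_*w.
\]
But $\beta_i=\alpha_{i+1}$ in $\Phi(H)$ for all $i$. Summing over $i$ gives $(q_4x)_*w=0$, and $q_4x$ is our inclusion of $H$ in $\Phi(H)$. The classes of degree less than $n$ were already killed in $R$.
\end{proof}

For $k\ge1$ write $\Phi_k(G)=\Phi^{k(k-1)/2}(G)$.

\begin{proposition}\label{finite}
Let $G$ be finitely generated and let $k\ge1$. There are a generating set $T$ of $\Phi_k(G)$ and a $G$-equivariant chain map
\[
C_{\le k}(G)\to C_{\le k}(\Phi_k(G),T).
\]
\end{proposition}

\begin{proof}
Each $C_j(G)$ is a free $\R G$-module. For $k=1$ take the identity in degree $0$, and send each free generator in degree $1$ to an edge path with the same boundary in $R(G,T)$, where $T$ is any generating set.

Suppose that $f$ and $T$ have been found for $k$. For every free generator $\gamma$ of $C_{k+1}(G)$ the chain $f(\partial\gamma)$ is a $k$-cycle in $C(\Phi_k(G),T)$. By Lemma \ref{kill} there is a single generating set $T'$ of $\Phi^k(\Phi_k(G))=\Phi_{k+1}(G)$ such that all these cycles bound in $C(\Phi_{k+1}(G),T')$. Choose a bounding chain for each $\gamma$ and extend equivariantly.
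\end{proof}

\section{An exact group without finite decomposition complexity}\label{exact}

Proposition \ref{finite} passes from a group to a larger one, whereas Lemma \ref{splice} calls for an infinite \emph{descending} sequence of groups. We obtain one by showing that the construction can be iterated along any recursive tree, and that exactness is too simple a property to recognise when the tree is well founded.

We use three classical results. A \emph{tree} is a non-empty set of finite sequences of natural numbers which is closed under taking initial segments. A \emph{recursive presentation} is a presentation on countably many generators with a recursively enumerable set of relators.
\begin{enumerate}
\item[(a)] (Higman, Neumann and Neumann; see \cite[Theorem IV.3.1]{LS}.) Every countable group $\Lambda$ embeds in a two-generator group $J(\Lambda)$ which is an HNN extension of the free product of $\Lambda$ with a free group of rank two. A presentation of $J(\Lambda)$ is obtained from one of $\Lambda$ by adding three generators and an explicit list of relators.
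\item[(b)] (Kleene; see \cite[Chapter 16]{Rogers}.) There is a uniformly recursive sequence of trees $(\cT_e)_{e\in\N}$ such that the set of $e$ for which $\cT_e$ has no infinite branch is not $\Sigma^1_1$.
\item[(c)] (Higman's embedding theorem, as proved in \cite[Chapter 12]{Rotman}.) Every finitely generated, recursively presented group $\Lambda$ embeds in a finitely presented group which is obtained from $\Lambda$ and free groups by finitely many free products and HNN extensions.
\end{enumerate}

\begin{proposition}\label{tower}
There are finitely generated groups $G_1\ge G_2\ge\cdots$, with generating sets $S_k$, such that $G_1$ is exact and recursively presented, and for every $k$
\begin{enumerate}
\item $G_k$ contains $\Z^k$,
\item there is a $G_{k+1}$-equivariant chain map $f^k:C_{\le k}(G_{k+1})\to C_{\le k}(G_k,S_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct groups $G(e,u)$, for $e\in\N$ and finite sequences $u$, with presentations that are recursive uniformly in $e$ and $u$. We require that $G(e,u)$ is trivial if $u\notin\cT_e$, and that if $u\in\cT_e$ has length $k-1$ then
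\begin{equation}\label{recursion}
G(e,u)=\Phi_k\bigl(J\bigl(\Z^k*G(e,u^\frown0)*G(e,u^\frown1)*\cdots\bigr)\bigr),
\end{equation}
where $u^\frown j$ is $u$ followed by $j$.

Free products, $J$ and $\Phi$ are effective operations on presentations. So there is a total recursive function $\Gamma(p,e,u)$ with the following description. If $u\notin\cT_e$, it returns an index for a presentation of the trivial group. If $u\in\cT_e$, it returns an index for the presentation on the right of \eqref{recursion}, in which the relators of the factor $G(e,u^\frown j)$ are those enumerated by the index that program $p$ outputs on input $(e,u^\frown j)$. If there is no output, then no relators are enumerated for that factor. By Kleene's recursion theorem some program $p$ computes the total function $(e,u)\mapsto\Gamma(p,e,u)$. The groups presented by its outputs satisfy our requirements, whether or not $\cT_e$ has an infinite branch. They are all finitely generated, by (a) and Lemma \ref{amalgam}.

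Let $I$ be the set of $e$ for which $G(e,\emptyset)$ is exact. By the permanence properties of exactness, (a) and Lemma \ref{amalgam}, the group $G(e,u)$ is exact whenever all the groups $G(e,u^\frown j)$ are. Well-founded induction shows that $I$ contains every $e$ for which $\cT_e$ has no infinite branch.

On the other hand $I$ is $\Sigma^1_1$. Indeed a countable group $G$ is exact if and only if its action on $\beta G$ is amenable \cite{HR,Ozawa}. This says that for every finite set $U\subseteq G$ and every $m\ge1$ there are a finite set $W\subseteq G$ and probability measures $(\xi_g)_{g\in G}$ supported in $W$ such that
\[
\norm{s\cdot\xi_g-\xi_{sg}}\le1/m\qquad\text{for all }s\in U,\ g\in G.
\]
We may take the measures to have rational values. Representing group elements by words, the data for all $U$ and $m$ can be coded by a single function $\N\to\N$. Equality of words in $G(e,\emptyset)$ is recursively enumerable, uniformly in $e$, so the conditions on this function are arithmetical.

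By (b) there is therefore some $e\in I$ for which $\cT_e$ has an infinite branch. Let $u_k$ be the initial segment of length $k-1$ of this branch, and put $G_k=G(e,u_k)$. By \eqref{recursion}, $G_k=\Phi_k(H)$ for a finitely generated group $H$ containing $\Z^k$ and $G_{k+1}$. This gives (1), and (2) is obtained by restricting the chain map of Proposition \ref{finite} from $C(H)$ to $C(G_{k+1})$.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{group}
There is a finitely presented exact group which does not have sFDC.
\end{theorem}

\begin{proof}
Take the groups $G_k$ of Proposition \ref{tower}. By (c), $G_1$ embeds in a finitely presented group $G$ which is built from $G_1$ and free groups by free products and HNN extensions. So $G$ is exact.

Let $Q$ be the splice of the complexes $E^k=C(G_k,S_k)$ along the restrictions of the maps $f^k$. A basis element of $Q$ is a tuple of elements of $G$, and we position it at its first entry. For $k\ge1$ the boundary map on $Q_k$ is $G_k$-equivariant, there are finitely many $G_k$-orbits of basis elements in $Q_k$, and $G_k$ acts on $G$ by isometries. Hence $Q$ is a controlled complex over $G$.

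For each $n$ choose a subgroup $\Lambda\cong\Z^n$ of $G_{n+1}$. Composing $f^n$ with the map of Lemma \ref{splice} gives a $\Lambda$-equivariant chain map $C_{\le n}(\Lambda)\to Q_{\le n}$. As in the proof of Theorem \ref{fp}, equivariance shows that $\Lambda$ is $n$-dominated by $Q$. Since $H_n^{uf}(\Lambda)\ne0$ and $n$ is arbitrary, Theorem \ref{vanishing} shows that $G$ does not have sFDC.
\end{proof}

\section{Amenable actions and remaining questions}

We end by returning to amenable actions. Let $G$ be the group of Theorem \ref{group}. Its action on $\beta G$ is free and topologically amenable, so by \cite{BNNW} the fundamental class $[G\curvearrowright\beta G]$ is non-zero in $H_0^{uf}(G\curvearrowright\beta G)$. Guentner, Willett and Yu \cite{GWY} introduced \emph{finite dynamical complexity} for actions. They showed that it implies amenability, and that for the action of a finitely generated group on its Stone-\v Cech compactification it is equivalent to FDC of the group. Thus a free, topologically amenable action on a compact Hausdorff space need not have finite dynamical complexity.

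Nothing depends on the use of two classes in a decomposition. If the children of each piece are divided into $l$ classes, the proof of Lemma \ref{refine} applies with $r=2e_{l(d+1)}$ and with $l(d+1)-1$ in place of $2d+1$. So our examples also fail to have the weak finite decomposition complexity of \cite{GTY2}.

Two natural questions are not settled here. The groups $\Phi(G)$ contain free subgroups when $G$ is infinite, so the group of Theorem \ref{group} is not amenable, and we do not know whether every amenable group has FDC. Theorem \ref{graph} shows that a positive answer for groups of intermediate growth could not follow from the growth condition alone. Nor do we know whether Thompson's group $F$ is exact. By Corollary \ref{thompson}, its exactness cannot be established by way of finite decomposition complexity.

\end{document}
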